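\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\fg{{\mathfrak g}}
\newcommand\fh{{\mathfrak h}}
\newcommand\fk{{\mathfrak k}}
\newcommand\fn{{\mathfrak n}}
\newcommand\ft{{\mathfrak t}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fu{{\mathfrak u}}
\newcommand\fj{{\mathfrak i}}
\newcommand\fso{\mathfrak{so}}
\newcommand\fsu{\mathfrak{su}}
\newcommand\fsp{\mathfrak{sp}}
\newcommand\fgl{\mathfrak{gl}}
\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\HH{{\mathbb H}}
\newcommand\FF{{\mathbb F}}
\newcommand\KK{{\mathbb K}}
\newcommand\cK{{\mathcal K}}
\newcommand\cB{{\mathcal B}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\Span{\operatorname{span}}
\newcommand\im{\operatorname{Im}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{co}[theo]{Corollary}
\newtheorem{lm}[theo]{Lemma}
\theoremstyle{definition}
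\newtheorem{de}[theo]{Definition}
\newtheorem{ex}[theo]{Example}

\begin{document}
\title{Berger algebras that are not holonomy algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Berger's criteria do not characterise the holonomy algebras of pseudo-Riemannian manifolds. In every signature of index at least three and dimension at least 22 we construct an indecomposable Berger algebra that is not the holonomy algebra of any metric. There are also such algebras in $\fsu(2,10)$ and $\fsp(2,18)$, and prolonging the criteria to all orders does not make them sufficient. From dimension 12 on, we find holonomy algebras of index three that belong to no real-analytic and to no geodesically complete metric. The obstructions come from abelian relations of webs.
\end{abstract}
\maketitle

\section{Introduction}

The holonomy algebra of a pseudo-Riemannian manifold records which tensors, spinors and distributions are locally parallel. The central problem of holonomy theory is to decide which subalgebras of $\fso(r,s)$ occur. The known classifications proceed in two steps. First one lists the Berger algebras, i.e., the subalgebras that are spanned by the values of their algebraic curvature tensors. Every holonomy algebra has this property by the Ambrose--Singer theorem \cite{AS}. Then one constructs a metric for each entry of the list.

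The second step has been completed for irreducible algebras \cite{Be,Br}, in Lorentzian signature \cite{Le,Ga1}, and for centralisers of self-adjoint operators \cite{BT}. In index three, Fino and Kath \cite{FK1} determined the indecomposable Berger algebras contained in $\fg_2^*\subset\fso(4,3)$. All of them have since been realised by local metrics \cite{FK2,V1,V2}. Results of this kind have led to the expectation that Berger algebras can be realised, see e.g.\ \cite{Bz}. If this were always so, the classification of holonomy algebras would be a purely algebraic problem. We know of one published statement to the contrary. According to Galaev \cite{Ga3}, certain Berger subalgebras of $\fu(1,n+1)$ are not holonomy algebras. However, in Section~\ref{SLK} we realise these algebras by real-analytic metrics.

In this paper we prove that the second step does fail, already in the index of $G_2^*$-manifolds, and that prolonging Berger's criteria does not rescue it. For $\fh\subset\fso(r,s)$ let $\underline\fh_k\subset\fh$ be the span of the values of all formal $k$-th derivatives of curvature tensors of type $\fh$, see Section~\ref{SK}. Berger's first criterion is $\underline\fh_0=\fh$. His second criterion, for metrics that are not locally symmetric, is $\underline\fh_1\ne0$. The condition $\underline\fh_k=\fh$ becomes stronger as $k$ grows. All the algebras in the following summary are indecomposable and satisfy both criteria of Berger.

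\begin{itemize}
\item If $r,s\ge3$ and $r+s\ge22$, then $\fso(r,s)$ contains a Berger algebra that is not a holonomy algebra. In larger dimension, but still in index three, we can achieve $\underline\fh_k=\fh$ for any given $k$ (Theorem~\ref{T1}).
\item If $r,s\ge5$ and $r+s\ge16$, there is such an algebra that satisfies $\underline\fh_k=\fh$ for all $k$ and is the image of a single curvature tensor (Theorem~\ref{T2}).
\item If $r,s\ge3$ and $r+s\ge12$, there is an algebra with the last two properties that is the holonomy algebra of a smooth metric, but of no germ of a metric, of no real-analytic metric and of no geodesically complete metric (Theorem~\ref{T2}).
\item There are Berger algebras in $\fsu(2,10)$ and in $\fsp(2,18)$ that are not holonomy algebras (Theorem~\ref{T3}). So the realisation theorem for $G_2^*$ does not extend to the Ricci-flat K\"ahler and hyper-K\"ahler families on Berger's list.
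\end{itemize}

The proofs use that a character of the holonomy algebra turns the curvature into a closed 2-form. We construct algebras for which the first Bianchi identity forces these forms to be basic for given foliations and to add up to zero. They then constitute an abelian relation of a web in the sense of \cite{BB,Da,PP}. For the algebras attached to webs in this way we solve the realisation problem in every signature (Theorem~\ref{TW}). Berger's criterion asks that all constant relations together span a certain abelian subalgebra, whereas a metric has to span it with a single relation. Theorem~\ref{T1} then reflects the finiteness of the rank of a web by curves \cite{Da}. Theorem~\ref{T2} reflects the classical fact that a planar 3-web with an abelian relation has vanishing Blaschke curvature \cite{BB,PP}. Our metrics are built from connections over an isotropic base. That any orthogonal Lie algebra can be made part of a holonomy algebra by using an isotropic plane was observed in \cite{Ga2}.

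We do not claim that our dimension bounds are optimal. In particular, we do not decide whether every Berger subalgebra of $\fso(4,3)$ is a holonomy algebra.

\textsc{Notation} Manifolds are smooth and connected. Throughout, $(V,\la\cdot,\cdot\ra)$ has signature $(r,s)$, and its index is $\min(r,s)$. We identify $V$ with $V^*$ and $\Lambda^2V$ with $\fso(V)$ by $(a\wedge b)y=\la a,y\ra b-\la b,y\ra a$. Thus $A\in\fso(V)$ is also the 2-form $A(y,y')=\la Ay,y'\ra$. Bivectors $a\wedge b$ are called simple. Subalgebras of $\fso(V)$ are considered up to conjugation. A subalgebra is indecomposable if it preserves no non-degenerate subspace other than $0$ and $V$.

\section{Holonomy algebras attached to webs}

\subsection{Curvature tensors and characters}\label{SK}

Let $\fg\subset\fso(V)$ be a subalgebra. We regard $R=\sum A_i\otimes B_i\in\fg\otimes\Lambda^2V$ as the $\fg$-valued 2-form $R(y,y')=\sum B_i(y,y')A_i$, and we put $\wedge R=\sum A_i\wedge B_i\in\Lambda^4V$. The $\fg$-valued 2-forms that satisfy the first Bianchi identity form the space
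$$\cK(\fg)=\{R\in S^2\fg\mid \wedge R=0\}.$$
In particular, $\chi\circ R\in\fg$ for all $\chi\in\fg^*$ and $R\in\cK(\fg)$.

Let $\cK^k(\fg)$ be the space of homogeneous polynomial maps $V\to\cK(\fg)$ of degree $k$ that are closed as $\fg$-valued 2-forms on $V$. For $k=1$ closedness is the second Bianchi identity, and the spaces $\cK^k(\fg)$, $k>1$, are the prolongations of $\cK^1(\fg)$. We denote by $\underline\fg_k\subset\fg$ the span of all values of all elements of $\cK^k(\fg)$. It is an ideal. Since directional derivatives map $\cK^{k+1}(\fg)$ to $\cK^k(\fg)$, Euler's formula gives $\underline\fg_{k+1}\subset\underline\fg_k$. For a simple element $A=a\wedge b$ of $\fg$ we have
\begin{equation}\label{Esimple}
\la a,\cdot\,\ra^k\,A\otimes A\in\cK^k(\fg),\quad\mbox{hence } A\in\underline\fg_k\mbox{ for all }k.
\end{equation}

\begin{lm}\label{LA}
Let $E'\subset V$ be non-degenerate, let $Q\subset E'^\perp$ be a subspace and suppose that
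$$\fg\subset\Lambda^2E'\oplus(Q\wedge E')\oplus\Lambda^2E'^\perp.$$
Let $\chi$ be a linear form on $\Lambda^2E'$, extended by zero to the other two summands. Then $\chi\circ R\in\Lambda^2(Q\oplus E')$ for all $R\in\cK(\fg)$.
\end{lm}

\begin{proof}
Since $\chi\circ R\in\fg$, only its component in $\Lambda^2E'^\perp$ is in question. Let $B$ and $\varepsilon$ be the components of $R$ in $\Lambda^2E'\otimes\Lambda^2E'^\perp$ and in $S^2(Q\wedge E')$. The component of $\wedge R$ in $\Lambda^2E'\wedge\Lambda^2E'^\perp\cong\Lambda^2E'\otimes\Lambda^2E'^\perp$ is $2B+\wedge\varepsilon$. It vanishes, so $B\in\Lambda^2E'\otimes\Lambda^2Q$.
\end{proof}

Now let $M$ be a pseudo-Riemannian manifold with holonomy algebra $\fg$ and curvature $R$. Passing to the universal cover, we will always assume that $M$ is simply connected when we derive obstructions. Then every $\fg$-invariant subspace of a tensor space defines a parallel subbundle, which we denote by the same letter. A character of $\fg$ is a linear form vanishing on $[\fg,\fg]$.

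\begin{lm}\label{LG}
\begin{enumerate}
\item If $\chi$ is a character of $\fg$, then $\chi\circ R$ is a closed 2-form on $M$. It vanishes on a connected open set $U$ if and only if $\chi$ vanishes on the holonomy algebra of $U$.
\item If $Q\subset V$ is invariant and $F$ is a closed section of $\Lambda^2Q$, then $\nabla_XF=0$ for all $X\in Q^\perp$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) The form $\chi$ is invariant under the holonomy group. So the assertions follow from the second Bianchi identity and the Ambrose--Singer theorem.

(2) The derivatives $\nabla_YF$ are sections of $\Lambda^2Q$, so they vanish when $X$ is inserted. Hence $(\nabla_XF)(Y,Z)=dF(X,Y,Z)=0$.
\end{proof}

\subsection{A construction of metrics}\label{SM}

From now on we fix a decomposition
$$V=P\oplus E\oplus P^*,$$
where $P$ and $P^*$ are isotropic and dual to each other and $E=(P\oplus P^*)^\perp$. Accordingly, we write points of $V$ as $y=v+x+u$, and we put $z=v+x\in P^\perp$. For $a\in P$ let $u_a=\la a,u\ra$, so that $du_a=a$. For vectors $p_i\in P$ we abbreviate $u_{p_i}$ to $u_i$.

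A $V$-valued coframe $\theta$ defines the metric $\la\theta,\theta\ra$. Its Levi-Civita form is the unique $\fso(V)$-valued 1-form $\omega$ with $d\theta+\omega\wedge\theta=0$. In this subsection we consider subalgebras
$$\fg=\fk\oplus W\oplus\Lambda^2P,\qquad \fk\subset\fgl(P)\oplus\fso(E),\quad W\subset P\wedge E,$$
where $\fgl(P)=P\wedge P^*$. We put
$$\cB=\{B\in\fk\otimes\Lambda^2P\mid \wedge B\in W\wedge W\}.$$
For $B\in\cB$ choose $\varepsilon_B\in S^2W$, linearly in $B$, such that $\wedge\varepsilon_B=-2\,(\wedge B)$. Then $R_B:=B+B^\top+\varepsilon_B$ is in $\cK(\fg)$. For $q,q'\in P^*$ and $e,e'\in E$ we have
$$R_B(q,q')=B(q,q')\in\fk,\qquad R_B(e,q)\in W,\qquad R_B(e,e')\in\Lambda^2P.$$

\begin{pr}\label{PM}
On a connected open set $U\subset P^*$, let $\gamma$ be a $\fg$-valued 1-form with curvature $\Omega=d\gamma+\gamma\wedge\gamma$, and let $\eta$ be a $V$-valued 1-form. Suppose that
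\begin{enumerate}
\item $d\eta+\gamma\wedge\eta=0$,
\item the $P^*$-component $\vartheta$ of $\eta$ is a coframe on $U$,
\item the $\fk$-component of $\Omega$ is $B(\vartheta\,\cdot\,,\vartheta\,\cdot)$ for a smooth map $B:U\to\cB$.
\end{enumerate}
Then
$$\theta=\eta+dz+\gamma z+\tfrac12R_B(x,\vartheta)x$$
is a coframe on $P^\perp\times U$. Its Levi-Civita form has values in $\fg$ and restricts to $\gamma$ on $\{0\}\times U$. In particular, the holonomy algebra of $\la\theta,\theta\ra$ is contained in $\fg$ and contains the holonomy algebra of $\gamma$.
\end{pr}

\begin{proof}
We call vectors tangent to $P^\perp$ vertical. The form $\theta$ is the identity on vertical vectors and has $P^*$-component $\vartheta$, so it is a coframe. Write $R=R_B$ and $\beta=\frac12R(x,\vartheta)x$. The form $\beta$ has values in $P$. Consider the $\fg$-valued form
$$\omega_0=\gamma+R(x,\vartheta)+\tfrac12R(x,dx).$$
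By (1), its torsion $T=d\theta+\omega_0\wedge\theta$ equals
$$T=\Omega z+d\beta+\gamma\wedge\beta+R(x,\vartheta)\wedge\theta+\tfrac12R(x,dx)\wedge\vartheta.$$
It has values in $P^\perp$ and vanishes where $z=0$. On two vectors that $\vartheta$ maps to $q$ and $q'$, its $E$-component is
$$R(q,q')x+R(x,q)q'-R(x,q')q=0,$$
by (3) and the Bianchi identity. Inserting a vertical vector with $E$-component $e$ into $T$ gives
$$\tfrac12R(e,\vartheta)x+\tfrac12R(x,\vartheta)e-R(x,\vartheta)e+\tfrac12R(x,e)\vartheta=0,$$
again by the Bianchi identity. Thus, via $\vartheta$, the torsion is at each point a linear map $\Lambda^2P^*\to P$.

The map $\operatorname{Hom}(P^*,\Lambda^2P)\to\operatorname{Hom}(\Lambda^2P^*,P)$ that sends $\zeta$ to $\zeta(q)q'-\zeta(q')q$ is injective, since a 3-tensor that is symmetric in its first two and skew in its last two arguments vanishes. So it is bijective. Hence there is a unique $\zeta$ such that $\omega_0+\zeta(\vartheta)$ is torsion-free, and $\zeta$ vanishes where $z=0$.
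\end{proof}

\begin{co}\label{C2}
Suppose that $\dim P=2$ and $\fk\wedge\Lambda^2P\subset W\wedge W$. Then $\fg$ is the holonomy algebra of a real-analytic metric.
\end{co}

\begin{proof}
Let $p_1,p_2$ and $q_1,q_2$ be dual bases of $P$ and $P^*$. For a curve $\Gamma:\RR\to\fg$ put
\begin{equation}\label{EGamma}
\gamma=\Gamma(u_1)\,du_2,\qquad \eta=q_1\,du_1+\Big(q_2+\int_0^{u_1}\Gamma(t)q_1\,dt\Big)du_2.
\end{equation}
Then (1) holds, and (2) holds for small $u_1$. Condition (3) is automatic since $\cB=\fk\otimes\Lambda^2P$. We have $\Omega=\Gamma'(u_1)\,du_1\wedge du_2$, and parallel transport along the $u_1$-axis is trivial. So the holonomy algebra contains $\Gamma'(t)$ for all small $t$. Now take $\Gamma(t)=\sum_{i\ge1}t^iX_i$ for a basis $X_1,X_2,\dots$ of $\fg$.
\end{proof}

For an arbitrary subalgebra $\fg\subset\fso(V)$, a \emph{$\fg$-wave} will be a coframe $\theta$ on $V$ that equals $dy$ on an open half-space and whose Levi-Civita form has values in $\fg$. We take its holonomy algebra at a point of this half-space.

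\begin{lm}\label{Lglue}
If $\fg$ is spanned by the holonomy algebras of finitely many $\fg$-waves, then $\fg$ is the holonomy algebra of a smooth metric on a connected open subset of $V$.
\end{lm}

\begin{proof}
For each wave choose an open Euclidean ball with centre in its flat half-space, so large that the restriction to the ball has the same holonomy algebra. Translate the waves until the closed balls are disjoint. Remove from $V$ the part of each boundary sphere that lies outside the corresponding half-space. The remaining set is open and connected. On it we use the waves inside the balls and $dy$ elsewhere. This is a smooth coframe whose Levi-Civita form has values in $\fg$. The centres of the balls can be joined by paths along which this form vanishes. Hence the holonomy algebra contains that of each wave.
\end{proof}

\subsection{Web algebras}\label{SW}

Let $\dim P\ge2$. Choose non-zero subspaces $P_1,\dots,P_m$ of $P$, not necessarily distinct, and a partition of $\{1,\dots,m\}$ into subsets, which we call blocks. Choose an orthogonal decomposition $E=E_0\oplus E_1\oplus\dots\oplus E_m$ with $\dim E_j=2$ for $j\ge1$. This can be arranged whenever
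\begin{equation}\label{Esig}
r,s\ge\dim P\quad\mbox{and}\quad r+s\ge2\dim P+2m.
\end{equation}
Let $J_j$ be a generator of $\Lambda^2E_j$. We define
\begin{align*}
\ft&=\Big\{\sum_{j=1}^mt_jJ_j\ \Big|\ \sum_{j\in C}t_j=0\mbox{ for every block }C\Big\},\\
W&=(P\wedge E_0)\oplus\bigoplus_{j=1}^mP_j\wedge E_j,\qquad \fn=W\oplus\Lambda^2P.
\end{align*}

\begin{de}
The solvable Lie algebra $\fh=\ft\ltimes\fn$ is called a \emph{web algebra}. An \emph{abelian relation} is a tuple $F=(F_1,\dots,F_m)$ of closed 2-forms on an open subset of $P^*$ such that $F_j$ has values in $\Lambda^2P_j$ and $\sum_{j\in C}F_j=0$ for every block $C$. We identify $F$ with the $\ft$-valued form $\sum J_j\otimes F_j$ and denote the span of its values by $\ft(F)\subset\ft$.
\end{de}

A closed form with values in $\Lambda^2P_j$ depends only on the variables $u_a$, $a\in P_j$. In other words, it is basic for the foliation of $P^*$ by the translates of the annihilator of $P_j$. These foliations constitute the web. Let $\ft_k$ be the sum of the spaces $\ft(F)$ over all abelian relations whose coefficients are homogeneous polynomials of degree $k$.

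\begin{theo}\label{TW}
Every web algebra $\fh$ is indecomposable and has the following properties.
\begin{enumerate}
\item $\underline\fh_k=\ft_k\ltimes\fn$ for all $k\ge0$.
\item $\fh$ is a holonomy algebra if and only if there is a polynomial abelian relation $F$ with $\ft(F)=\ft$. In this case it is the holonomy algebra of a polynomial metric on $V$.
\end{enumerate}
\end{theo}

For the proof, let $\chi_j$ be the coefficient of $J_j$. It is a character of $\fh$.

\begin{lm}\label{LW}
If $R\in\cK(\fh)$, then $(\chi_1\circ R,\dots,\chi_m\circ R)$ is a constant abelian relation. The same holds for $R\in\cK(\fa\ltimes\fh)$ if $\fa\subset\fgl(P)$ is a subalgebra preserving all $P_j$.
\end{lm}

\begin{proof}
Lemma~\ref{LA} gives $\chi_j\circ R\in\Lambda^2(P_j\oplus E_j)$. By the definition of $\ft$, the sum of these forms over each block is zero. Terms involving $E_j$ occur only in the $j$-th summand, so they vanish.
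\end{proof}

\begin{proof}[Proof of Theorem \ref{TW}]
Let $\pi$ be the orthogonal projection onto an invariant non-degenerate subspace, and let $A=a\wedge b\ne0$ be a simple element of $\fn$. Then $\pi A=A\pi$ is skew and has its image in $\Span\{a,b\}$. So it is a multiple of $A$, and $\pi$ is scalar on $\Span\{a,b\}$. It follows first that $\pi$ is scalar on $P$ and then that it is scalar on $P^\perp$. Hence the kernel or the image of $\pi$ lies in $P$ and is therefore zero. Thus $\fh$ is indecomposable.

(1) Since $\fn$ is spanned by simple elements, $\fn\subset\underline\fh_k$ by (\ref{Esimple}). Lemma~\ref{LW} shows that $\underline\fh_k\subset\ft_k\ltimes\fn$. Conversely, let $F$ be a homogeneous relation of degree $k$. Fix $j$ and write $J_j=dx_1\wedge dx_2$, where the linear functions $x_1,x_2$ are given by vectors in $E_j$. Let $\alpha$ be a homogeneous primitive of $F_j$ in the variables $u_a$, $a\in P_j$. Put $h=x_1(\alpha\otimes dx_2+dx_2\otimes\alpha)$. In terms of the linear functions $y^\mu$ given by a basis of $P_j\oplus E_j$, we form the linearised curvature
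$$R_j=\sum\partial_\lambda\partial_\rho h_{\mu\nu}\,(dy^\lambda\wedge dy^\mu)\otimes(dy^\rho\wedge dy^\nu).$$
It is symmetric, closed and homogeneous of degree $k$, and $\wedge R_j=0$. Both of its factors lie in $\Lambda^2(P_j\oplus E_j)\subset\RR J_j\oplus\fn$, and $\chi_j\circ R_j=d\alpha=F_j$. Hence $R=\sum_jR_j$ is congruent to $F$ modulo $\fn$-valued forms. Thus $R\in\cK^k(\fh)$ and $\ft(F)\subset\underline\fh_k$.

(2) Let $M$ have holonomy algebra $\fh$. Since $\fh$ annihilates $P$, the elements of $P$ define parallel 1-forms. They are the differentials of the components of a submersion $u:M\to P^*$. By Lemmas~\ref{LG} and~\ref{LW}, the $\ft$-component $F$ of the curvature is locally the pull-back of an abelian relation under $u$. So the derivatives of its coefficients with respect to $u$ are functions on $M$. At each point, the homogeneous Taylor components of $F$ are abelian relations.

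The sequence $\ft_k$ is decreasing. Choose $l\ge1$ such that $\ft_k=\ft_l$ for all $k\ge l$. Let $F'$ be the Taylor polynomial of $F$ of degree $l-1$ at one point of $M$. Suppose that $\chi\in\ft^*$ vanishes on $\ft(F')+\ft_l$. Then the derivatives of $\chi\circ F$ of order $l$ vanish everywhere, and those of lower order vanish at one point. Since $M$ is connected, $\chi\circ F=0$. Lemma~\ref{LG} gives $\chi=0$. Consequently, $\ft(F')+\ft_l=\ft$. For a polynomial relation, the span of its values is the sum of the spans for its homogeneous components. Adding suitable homogeneous relations of pairwise different degrees $\ge l$ to $F'$, we therefore obtain a polynomial relation that spans $\ft$.

Conversely, let $F$ be any polynomial relation. We realise $\fg=\ft(F)\ltimes\fn$ by Proposition~\ref{PM}, using forms $\eta$ for which $\eta-du$ has values in $P$. Then $\vartheta=du$, and condition (1) becomes the linear equation $d\eta+\gamma\wedge du=0$. We start with $\eta=du$ and with a polynomial $\ft(F)$-valued primitive $\gamma$ of $F$. Condition (3) holds with $B=F$ because $J_j\wedge\Lambda^2P_j\subset W\wedge W$.

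The ideal $\fn$ is spanned by non-zero elements $A=a\wedge e$ with $a\in P$ and either $e\in E$ or $e\in P$. In the first case choose $b\in P\setminus\RR a$, and in the second case put $b=e$. For a function $\phi$ of one variable, the forms
\begin{equation}\label{Ewave}
\gamma'=\phi'(u_b)\,du_a\cdot A,\qquad
\eta'=\begin{cases}0&\mbox{if }e\in E,\\ -\phi(u_b)\,du_a\cdot a&\mbox{if }e\in P\end{cases}
\end{equation}
satisfy $d\eta'+\gamma'\wedge du=0$. So we may add them to $\gamma$ and $\eta$. This does not change $B$.

Let $\fj$ be the span of the values of $\Omega$ and of all its covariant derivatives at $0$. It lies in the holonomy algebra of $\gamma$, and initially $\fj=\ft(F)$. Choose $k$ such that the derivatives of order less than $k$ span $\fj$, and add (\ref{Ewave}) with $\phi(t)=t^{k+2}$. Then $\Omega$ changes by $d\gamma'+O(|u|^{k+1})$. At $0$, the derivatives of order less than $k$ do not change. Those of order $k$ change by multiples of $A$ that are not all zero. So the new space $\fj$ contains the old one and $A$. After finitely many steps, $\fj=\fg$.
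\end{proof}

\section{Berger algebras without a metric}

\subsection{Algebras of index three}

\begin{theo}\label{T1}
Let $k\ge0$, $r,s\ge3$ and $r+s\ge6+(k+4)(k^2+3k+4)$. Then there is an indecomposable solvable subalgebra $\fh\subset\fso(r,s)$ with $\underline\fh_k=\fh$ and $\underline\fh_1\ne0$ that is not the holonomy algebra of any pseudo-Riemannian manifold.

In particular, Berger's criteria are insufficient in every signature of index at least three and dimension at least $22$.
\end{theo}

\begin{proof}
Let $p_0,p_1,p_2$ be a basis of $P$ and let $\tau_1,\dots,\tau_{k+4}$ be distinct real numbers. We put
\begin{align*}
P_j&=\Span\{p_0+\tau_jp_1,\ p_1+\tau_jp_2\},\\
\sigma_j&=p_0\wedge p_1+\tau_j\,p_0\wedge p_2+\tau_j^2\,p_1\wedge p_2.
\end{align*}
Then $\sigma_j$ spans $\Lambda^2P_j$. Let $\fh$ be the web algebra with $N=\binom{k+2}2+1$ blocks, each consisting of $P_1,\dots,P_{k+4}$. Our assumption on $r,s$ is exactly (\ref{Esig}). We have $\underline\fh_1\supset\fn\ne0$.

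Let us consider a single block. For $c_j=\prod_{l\ne j}(\tau_j-\tau_l)^{-1}$, the vectors $(c_j\tau_j^i)_j$, $0\le i\le k+2$, form a basis of the hyperplane $\sum t_j=0$, by Lagrange interpolation. The forms
$$F_j=c_j(u_0+\tau_ju_1)^k\sigma_j$$
are closed. The coefficients of $F=(F_j)$ are non-zero multiples of these basis vectors, and each of them occurs. So $F$ is an abelian relation that spans the part of $\ft$ belonging to the block. Hence $\ft_k=\ft$, and $\underline\fh_k=\fh$ by Theorem~\ref{TW}.

Now let $(f_j\sigma_j)$ be an arbitrary abelian relation of the block. We bound the degree of $f_1$ by Abel's method of elimination. Let $\partial_j$ be the derivative along $(\tau_j^2,-\tau_j,1)$, which spans the annihilator of $P_j$. Closedness means $\partial_jf_j=0$. The equation $\sum f_j\sigma_j=0$ implies
$$\sum_j(\tau_j-\tau_2)(\tau_j-\tau_b)f_j=0,\qquad b=3,\dots,k+4.$$
We apply $D_b=\prod_{l\ne1,2,b}\partial_l$ and obtain $D_bf_1=0$. Modulo $\partial_1$, the operators $\partial_3,\dots,\partial_{k+4}$ are pairwise independent. Thus, modulo $\partial_1$, the $k+2$ operators $D_b$ form a basis of the homogeneous constant coefficient operators of order $k+1$. Consequently, $f_1$ is a polynomial of degree at most $k$ in the two variables $u_0+\tau_1u_1$ and $u_1+\tau_1u_2$.

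These polynomials form a space of dimension $N-1$. So, for every abelian relation $F$ of the whole web, the first components of the $N$ blocks are linearly dependent. The corresponding $N$ characters are linearly independent on $\ft$. Hence $\ft(F)\ne\ft$, and $\fh$ is not a holonomy algebra by Theorem~\ref{TW}.
\end{proof}

\begin{ex}
For $k=0$ we get a 41-dimensional Berger algebra in $\fso(3,19)$. There are two blocks of four planes, and $\ft=\ft'\oplus\ft''\cong\RR^3\oplus\RR^3$. Each block has only one abelian relation up to a constant factor. A metric can choose the two factors, but its curvature then spans at most three of the six dimensions of $\ft$. By the proof of Theorem~\ref{TW}, the ideals $\ft'\ltimes\fn$ and $\ft''\ltimes\fn$ are holonomy algebras, while their sum is not.
\end{ex}

\subsection{Algebras that satisfy the criteria to all orders}

The obstruction in Theorem~\ref{T1} is linear. We now turn to a quadratic one. Recall that the local holonomy algebra at a point is the holonomy algebra of all sufficiently small connected neighbourhoods. For a real-analytic metric it equals the holonomy algebra \cite[Ch.~II, \S10]{KN}. We consider the property
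\begin{equation}\tag{$*$}
\underline\fg_k=\fg\mbox{ for all }k,\mbox{ and }R(\Lambda^2V)=\fg\mbox{ for some }R\in\cK(\fg).
\end{equation}

\begin{theo}\label{T2}
\begin{enumerate}
\item If $r,s\ge3$ and $r+s\ge12$, then there is an indecomposable subalgebra $\fg\subset\fso(r,s)$ satisfying $(*)$ such that
\begin{enumerate}
\item $\fg$ is not the local holonomy algebra of any metric at any point, hence not the holonomy algebra of a real-analytic metric,
\item $\fg$ is not the holonomy algebra of a geodesically complete metric,
\item $\fg$ is the holonomy algebra of a smooth metric on a connected open subset of $\RR^{r+s}$.
\end{enumerate}
\item If $r,s\ge5$ and $r+s\ge16$, then there is an indecomposable subalgebra $\fg\subset\fso(r,s)$ satisfying $(*)$ that is not the holonomy algebra of any pseudo-Riemannian manifold.
\end{enumerate}
\end{theo}

We treat both cases together, taking $\FF=\RR$ for (1) and $\FF=\CC$ for (2). Let $P=\RR p_0\oplus P'$, where $P'$ is an $\FF$-vector space with basis $p_1,p_2$, and put $p_3=-p_1-p_2$. Let $\fh$ be the web algebra with the single block
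$$P_j=\RR p_0\oplus\FF p_j,\qquad j=1,2,3.$$
Again the assumptions on $r,s$ are (\ref{Esig}). Let $\fa\subset\fgl(P)$ consist of the maps that annihilate $p_0$ and act on $P'$ by a scalar in $\FF$. We define
$$\fg=\fa\ltimes\fh$$
and denote the projection onto $\fa\cong\FF$ by $\lambda$. The algebra $\fg$ is indecomposable since $\fh$ is.

Let $V'$ be the sum of $P'$ and the annihilator of $p_0$ in $P^*$. We view this annihilator as the $\FF$-dual of $P'$, with dual basis $q_1,q_2$. Then the metric of $V'$ is the real part of an $\FF$-bilinear form $(\cdot,\cdot)$. Forming wedge products over $\FF$, we put
$$H=q_1\wedge p_1+q_2\wedge p_2,\qquad \sigma=p_1\wedge p_2,\qquad z_a=(p_a,\cdot\,),$$
and we extend these by zero to $V'^\perp$. Then $\fa=\FF H$ and $\FF\sigma\subset\Lambda^2P$.

\begin{lm}
The algebra $\fg$ satisfies $(*)$.
\end{lm}

\begin{proof}
The abelian relation $F_j=u_0^k\,p_0\wedge p_j$ spans $\ft$, so $\fh\subset\underline\fg_k$. Over $\FF$ we have $H\wedge\sigma=0$, $p_1\wedge\sigma=0$ and $p_1\wedge H=-q_2\wedge\sigma$. Hence
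$$R^k=z_1^k\,(H\otimes\sigma+\sigma\otimes H)+kz_1^{k-1}(q_2,\cdot\,)\,\sigma\otimes\sigma$$
satisfies the first Bianchi identity and is closed. Thus $R^k\in\cK^k(\fg)$, and $\lambda\circ R^k=z_1^k\sigma$. This proves $\underline\fg_k=\fg$.

Let $B=\sum J_j\otimes(p_0\wedge p_j)$, and let $(A_i)$ be a basis of $\fn$ consisting of simple elements. Consider $R=R_B+R^0+t\sum A_i\otimes A_i\in\cK(\fg)$ as a symmetric form on $\fg^*=(\fa\oplus\ft)^*\oplus\fn^*$. It has the block form $\left(\begin{smallmatrix}0&S^\top\\ S&C\end{smallmatrix}\right)$. The map $S:\chi\mapsto\chi\circ R$ is injective, since $\chi_j\circ R=p_0\wedge p_j$ and $\lambda\circ R=\sigma$. For large $t$ the block $C$ is positive definite. Then $S^\top C^{-1}S$ is invertible, so $R$ is non-degenerate. Therefore $R(\Lambda^2V)=\fg$.
\end{proof}

Suppose that $M$ has holonomy algebra $\fg$. We put $F=(\chi_j\circ R)_{j=1,2,3}$ and $\Phi=\lambda\circ R$. By Lemma~\ref{LG} these forms are closed, and neither $F$ nor $\Phi$ vanishes identically. The $\FF$-span of $z_1,z_2$ defines a parallel subbundle $Z\subset T^*M\otimes\FF$.

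\begin{pr}\label{PO}
The form $\Phi$ is a section of $\Lambda^2Z$, and $F$ is parallel along $p_0^\perp$. At every point of $M$, we have $F=0$ or $\Phi=0$.
\end{pr}

\begin{proof}
For $c\in\FF$ and $a=1,2$ we have
$$\la R(X,Y)\,cp_a,X'\ra=\operatorname{Re}\big(c\,\Phi(X,Y)\,z_a(X')\big).$$
So the Bianchi identity gives $\Phi\wedge z_a=0$, and $\Phi$ is a multiple of $z_1\wedge z_2$.

Next we determine the space $L$ of constant abelian relations. We have $\Lambda^2P_j=(p_0\wedge\FF p_j)\oplus\Lambda^2_\RR(\FF p_j)$. The three spaces $\Lambda^2_\RR(\FF p_j)$ are zero for $\FF=\RR$ and are independent lines for $\FF=\CC$. Hence
$$L=\{(p_0\wedge fp_j)_{j=1,2,3}\mid f\in\FF\}\cong\FF,$$
and $\fg$ acts on $L$ by multiplication by $\lambda$. By Lemma~\ref{LW}, $F$ is a section of the parallel bundle $L$. Each projection $L\to\Lambda^2P_j$ is injective. So Lemma~\ref{LG}\,(2) shows that $F$ is parallel along every $P_j^\perp$, and thus along $P_1^\perp+P_2^\perp=p_0^\perp$. This distribution is integrable. Therefore
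$$0=R(X,Y)\cdot F=\Phi(X,Y)F\qquad\mbox{for }X,Y\in p_0^\perp.$$
Since $z_1\wedge z_2$ does not vanish on $p_0^\perp$, the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
(1) Here $Z=P'$, so $\Phi$ is parallel along $P'^\perp$ by Lemma~\ref{LG}.

(1)(a) Let $M$ have holonomy algebra $\fg$. Every point lies in a coordinate cube with coordinates $w_0,w_1,w_2,\dots$ such that $p_0^\perp=\ker dw_0$ and $P'^\perp=\ker dw_1\cap\ker dw_2$. In this cube, the set $\{F\ne0\}$ is a union of level sets of $w_0$, and the set $\{\Phi\ne0\}$ is a union of level sets of $(w_1,w_2)$. If both sets were non-empty, they would meet. By Proposition~\ref{PO}, one of them is empty. So the holonomy algebra of the cube is strictly smaller than $\fg$. Applied to a small neighbourhood of a point, this shows that $\fg$ is not a local holonomy algebra.

(1)(b) Assume that $M$ is complete. The parallel 1-form $p_0$ is the differential of a function $f$, which is affine along geodesics. The set $\mathcal E=\{X\in TM\mid df(X)=1\}$ is connected. For $c\in\RR$, the continuous map
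$$\mathcal E\cap T_xM\ni X\longmapsto\exp_x\big((c-f(x))X\big)$$
sends $\mathcal E$ onto $f^{-1}(c)$. Hence the level sets of $f$ are connected leaves of $p_0^\perp$.

Choose a point where $\Phi\ne0$ and a vector $X\in P'^\perp$ at this point with $df(X)=1$. The geodesic with initial velocity $X$ stays tangent to $P'^\perp$. So $\Phi\ne0$ along it, and therefore $F=0$ along it. The geodesic meets every level set of $f$, and $F$ is parallel along these level sets. Thus $F=0$ on $M$, a contradiction.

(1)(c) Let $\psi\ne0$ be a smooth function on $\RR$ that vanishes on $(-\infty,0]$. Proposition~\ref{PM} yields the following $\fg$-waves. For $\gamma=\psi(u_0)\sum_{j=1}^3du_j\cdot J_j$ and $\eta=du$, the holonomy algebra contains $\ft$. For $\gamma=\gamma'$ and $\eta=du+\eta'$ as in (\ref{Ewave}) with $\phi=\psi$, it contains $A$. Such elements $A$ span $\fn$.

Finally, we use (\ref{EGamma}) with $P'$ in place of $P$, for the algebra $\RR H\oplus\Lambda^2P'$ and the curve $\Gamma=\psi H$. This is allowed since $H\wedge\sigma=0$. Because of $Hq_1=-q_1$, the form $\vartheta$ is a coframe everywhere. We obtain a wave whose holonomy algebra contains $H$. Now apply Lemma~\ref{Lglue}.

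(2) Assume that $M$ has holonomy algebra $\fg$. Since $Z$ is parallel, it generates a differential ideal. Moreover, $Z\cap\bar Z=0$. By the complex Frobenius theorem \cite{Ni}, a subbundle of $T^*M\otimes\CC$ with these two properties is locally spanned by differentials of complex functions. So locally $\Phi=\kappa\,dw_1\wedge dw_2$ for a submersion $(w_1,w_2)$ into $\CC^2$. As $\Phi$ is closed, $\kappa$ is locally a holomorphic function of $w_1,w_2$. Since $M$ is connected and $\Phi$ is not identically zero, the set $\{\Phi\ne0\}$ is dense. Proposition~\ref{PO} gives $F=0$ on $M$, a contradiction.
\end{proof}

\subsection{Algebras contained in $\fsu(2,10)$ and $\fsp(2,18)$}

\begin{theo}\label{T3}
Each of the Lie algebras $\fsu(2,10)\subset\fso(4,20)$ and $\fsp(2,18)\subset\fso(8,72)$ contains an indecomposable subalgebra that satisfies both criteria of Berger and is not the holonomy algebra of any pseudo-Riemannian manifold.
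\end{theo}

\begin{proof}
Let $\KK$ be $\CC$ or $\HH$ and put $N=\dim_\RR\KK$. Let $V_0=\RR^2\oplus\RR^{4N}\oplus(\RR^2)^*$, where the outer summands are isotropic and $\RR^{4N}$ is Euclidean with orthonormal basis $e_{ij}$, $1\le i\le N$, $1\le j\le4$. Put $V=V_0\otimes_\RR\KK$, with scalars acting on the right. The algebra $\fu$ of $\KK$-linear elements of $\fso(V)$ is $\fu(2,10)$ or $\fsp(2,18)$. For $a\in V_0$ and $f\in\im\KK$, we write $a^2f$ for the map $y\otimes c\mapsto\la a,y\ra a\otimes fc$. For fixed $a$ these maps form the space $\fu\cap\Lambda^2(a\otimes\KK)$.

Choose pairwise independent vectors $\ell_1,\dots,\ell_4\in\RR^2$. Up to a factor, their squares satisfy exactly one relation $\sum c_j\ell_j^2=0$, and all $c_j$ are non-zero. We put
\begin{gather*}
P=\RR^2\otimes\KK,\qquad P_j=\ell_j\otimes\KK,\qquad E_{ij}=e_{ij}\otimes\KK,\qquad J_{ij}=e_{ij}^2\,\mathbf i,\\
W_{ij}=\fu\cap(P_j\wedge E_{ij})\cong\operatorname{Hom}_\KK(E_{ij},P_j),\\
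\ft=\Big\{\sum t_{ij}J_{ij}\ \Big|\ t_{ij}\in\RR,\ \sum_jt_{ij}=0\mbox{ for all }i\Big\},\\
\fh=\ft\oplus\bigoplus_{i,j}W_{ij}\oplus\sum_j\ell_j^2\im\KK.
\end{gather*}
Different spaces $W_{ij}$ commute. Moreover, $[J_{ij},W_{ij}]=W_{ij}$ and $[W_{ij},W_{ij}]=\ell_j^2\im\KK$. So $\fh$ is a Lie algebra that is generated by $\ft$ as an ideal. For $\KK=\CC$ it consists of trace-free maps.

Let $\pi$ be an orthogonal projection commuting with $\fh$. The coefficients $\chi_{ij}$ of the $J_{ij}$ are non-zero on $\ft$ and pairwise different up to sign. Hence $\pi$ preserves every $E_{ij}$. If $e\in E_{ij}$ is an eigenvector of $\pi$, then $\pi$ acts on $W_{ij}e=P_j$ by the same eigenvalue. So $\pi$ is scalar on $P_j\oplus E_{ij}$. Since $P_1,\dots,P_4$ are pairwise complementary in $P$, all these scalars agree. As in Theorem~\ref{TW}, it follows that $\fh$ is indecomposable.

We claim that
\begin{equation}\label{EWW}
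J_{ij}\wedge\ell_j^2\,\mathbf i\in W_{ij}\wedge W_{ij}.
\end{equation}
Let $(\epsilon_a)$ be an orthonormal real basis of $\KK$. For $c\in\KK$ of norm one, the bivector $w_c=\sum_a(\ell_j\otimes\epsilon_a)\wedge(e_{ij}\otimes c\epsilon_a)$ lies in $W_{ij}$. Identify $\Lambda^2P_j\wedge\Lambda^2E_{ij}$ with $\operatorname{End}(\Lambda^2_\RR\KK)$. Then $-\frac12w_c\wedge w_c$ is the map induced by left multiplication by $c$. For $\KK=\CC$ this proves (\ref{EWW}). For $\KK=\HH$, the space $\Lambda^2_\RR\HH$ is the sum of the left and of the right multiplications by $\im\HH$, and the induced map is $\operatorname{Ad}_c\oplus\operatorname{id}$. The differences $\operatorname{Ad}_c-\operatorname{Ad}_{c'}$ span $\operatorname{End}(\im\HH)$, so (\ref{EWW}) holds again.

Fix $i$ and put $B=\sum_jJ_{ij}\otimes c_j\ell_j^2\,\mathbf i$. By (\ref{EWW}), there is an $\varepsilon\in\bigoplus_jS^2W_{ij}$ with $B+B^\top+\varepsilon\in\cK(\fh)$. The values of this tensor on $P^*$ span the $i$-th block of $\ft$. Hence the ideal $\underline\fh_0$ contains $\ft$, and so it equals $\fh$. The complexification of $\ell_1^2\im\KK$ contains a non-zero simple bivector. So (\ref{Esimple}), applied over $\CC$, shows that $\cK^1(\fh)\ne0$.

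Finally, assume that $M$ has holonomy algebra $\fh$. The proof of Lemma~\ref{LW} shows that $\chi_{ij}\circ R\in\fh\cap\Lambda^2P_j=\ell_j^2\im\KK$ and $\sum_j\chi_{ij}\circ R=0$. Thus $\chi_{ij}\circ R=c_j\ell_j^2f_i$ for functions $f_i:M\to\im\KK$. By Lemma~\ref{LG}, $df_i$ vanishes on $P_1^\perp+P_2^\perp=TM$. So $f_1,\dots,f_N$ are constant. They are linearly dependent because $\dim\im\KK=N-1$. Hence a non-trivial combination of the independent characters $\chi_{11},\dots,\chi_{N1}$ annihilates the curvature. This contradicts Lemma~\ref{LG}.
\end{proof}

\section{Holonomy of Lorentz--K\"ahler manifolds}\label{SLK}

Let us compare our construction with \cite{Ga3}, using the numbering of the arXiv version. Theorem~5.1 of that paper lists the indecomposable Berger subalgebras of $\fu(1,n+1)$, $n\ge1$, that preserve an isotropic complex line. Theorem~3.1 lists the holonomy algebras. The second list omits some members of the first family of Theorem~5.1, which are stated there not to be holonomy algebras.

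In our notation this family looks as follows. We have $P=\CC p$ and $E=\CC^m\oplus\CC^{n-m}$. Let $L_0$ be a real form of $\CC^{n-m}$ and put
$$\sigma=p\wedge ip,\qquad w_f=p\wedge f+ip\wedge if,\qquad W=\{w_f\mid f\in\CC^m\oplus L_0\}.$$
The family consists of the algebras $\fg=\fk\oplus W\oplus\RR\sigma$, where $\fk$ is a subalgebra of $\RR H\oplus\RR X\oplus\fu(m)$. Here $H$ is the identity of $\fgl(P)$. The element $X$ acts on $P$ by $i$ and on $E$ by $\sum_lf_l\wedge if_l$, where $(f_l)$ is a real orthonormal basis of $L_0$. The latter operator is denoted by $i\operatorname{id}_{\CC^{n-m}}+\theta$ in \cite{Ga3}.

\begin{pr}
Each of these algebras is the holonomy algebra of a real-analytic Lorentz--K\"ahler metric.
\end{pr}

\begin{proof}
We have $w_f\wedge w_f=-2\,\sigma\wedge f\wedge if$ and $\fgl(P)\wedge\sigma=0$. The bivectors $f\wedge if$, $f\in\CC^m$, span $\fu(m)$. Hence $\fk\wedge\sigma\subset W\wedge W$, and Corollary~\ref{C2} applies.
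\end{proof}

So the omitted algebras have to be added to the list of holonomy algebras. We make the smallest case explicit.

\begin{ex}
Let $n=1$, $m=0$ and $L_0=\RR f$, and let $\fg=\Span\{H,w_f,\sigma\}\subset\fsu(1,2)$. Put $p_1=p$, $p_2=ip$ and $\Gamma(t)=tH+t^2w_f+t^3\sigma$. On $V\cong\RR^6$ consider the polynomial coframe
$$\theta=dy+\Big(\Gamma(u_1)z+\int_0^{u_1}\Gamma(t)q_1\,dt\Big)du_2.$$
Then $d\theta+\Gamma(u_1)\,du_2\wedge\theta=\Gamma'(u_1)z\ du_1\wedge du_2$, and $\Gamma'(u_1)z\in P$. So the Levi-Civita form differs from $\Gamma(u_1)\,du_2$ by an $\RR\sigma$-valued form that vanishes for $z=0$. Hence the holonomy algebra of $\la\theta,\theta\ra$ is $\Span\{\Gamma'(t)\mid t\in\RR\}=\fg$.
\end{ex}

\end{document}
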